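\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ka}{\mathrm{Ka}}
\newcommand{\Hb}{\overline H}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Turbulent flame speed at small Karlovitz number]{Turbulent Flame Speed Exists in Every Dimension at Small Karlovitz Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In three dimensions, the curvature G-equation can fail to have a turbulent flame speed, even in a shear flow. We prove that this never happens when the Karlovitz number, the product of the Markstein length and the largest velocity gradient, is below a constant depending only on the dimension. Under this condition the equation homogenizes, with or without the strain correction, in every smooth periodic incompressible flow, steady or unsteady and of any amplitude. It also homogenizes in steady isotropic random flows with uniformly vanishing mean drift. In the periodic case we bound, with optimal exponents, how much curvature can change the flame speed. The main step is to show that every burned point lies within a bounded number of Markstein lengths of a fully burned ball.
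\end{abstract}

\maketitle

\section{Introduction}
In the G-equation model of premixed combustion \cite{Peters}, the flame is the boundary of the burned region $\{G\le0\}$. It is carried by a prescribed flow $V$ and advances into the unburned gas at the local burning velocity $s_l$:
\[
G_t+s_l|DG|+V(x,t)\cdot DG=0\qquad\text{in }\R^n\times(0,\infty),\quad n\ge2 .
\]
We normalize the speed of a flat unstrained flame to one. With Markstein's correction \cite{Markstein} for flame stretch, the equation becomes
\begin{equation}\label{eq:G}
G_t+\bigl(1-d\kappa+m\,d\,\nu\cdot DV\nu\bigr)_+|DG|+V\cdot DG=0,
\qquad \nu=\frac{DG}{|DG|},\quad \kappa=\diver\nu .
\end{equation}
Here $d>0$ is the Markstein length, and the positive part prevents the flame from retreating into burned gas. The choice $m=0$ gives the curvature G-equation, and $m=1$ gives the full model with curvature and strain; see the survey \cite{XYR}. We treat both. Throughout, $V$ is smooth and bounded together with all its derivatives, $D$ is the spatial gradient, and $\|\cdot\|$ is the supremum of the Euclidean or operator norm.

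The \emph{turbulent flame speed}, or \emph{effective burning velocity}, in the direction $p$ is the constant $\Hb_d(p)=-\lim_{t\to\infty}G(x,t)/t$, where $G(x,0)=p\cdot x$. Its existence is tied to homogenization, that is, to the convergence of
\begin{equation}\label{eq:scale}
G^\eps(x,t)=\eps G(x/\eps,t/\eps),\qquad\text{where $G$ solves \eqref{eq:G} with }G(x,0)=g(\eps x)/\eps .
\end{equation}
The two basic questions are whether $\Hb_d$ exists and how it depends on $d$.

For $d=0$, existence holds in all periodic incompressible flows \cite{CNS,XY}, and random flows are treated in \cite{CS}. For $d>0$ and $m=0$, Gao, Long, Xin and Yu \cite{GLXY} proved existence in the planar cellular flow. Their game analysis uses the structure of planar streamlines, and they asked what happens in three-dimensional flows such as the ABC flow \cite[Question~3]{GLXY}. Mitake, Mooney, Tran, Xin and Yu \cite{MMTXY} showed that in shear flows in dimensions $n\ge3$, the speed can cease to exist beyond a critical intensity. Strain without curvature can also destroy it \cite{Caprio}. We know of no existence result for general three-dimensional flows that are faster than the laminar flame, however small $d>0$ is.

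As for the dependence on $d$, curvature slows the flame in planar shear flows \cite{LXY}. Recently Tran, Xin and Yu \cite{TXY} found a three-dimensional shear flow in which it speeds the flame up, by an amount of order $d$.

In this paper we answer both questions for general flows in the regime where the dimensionless quantity
\[
\Ka=d\,\|DV\|
\]
is small. It compares the response time of the flame with the shortest time scale of the flow, so we call it the Karlovitz number. Small Karlovitz numbers correspond to the flamelet regime, for which the G-equation is intended \cite{Peters,XYR}. The speed $\|V\|$ may be arbitrarily large.

\begin{theorem}\label{theo:main}
There are constants $K_n,C_n>0$, depending only on $n$, with the following property. Let $V$ be $\Z^{n+1}$-periodic, with $\diver V=0$ and $\Ka\le K_n$. Then there is a continuous, positively $1$-homogeneous function $\Hb_d:\R^n\to\R$ such that

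{\rm(i)} the solution of \eqref{eq:G} with $G(x,0)=p\cdot x$ satisfies
\[
|G(x,t)-p\cdot x+\Hb_d(p)t|\le C_n(1+d)(1+\|V\|)|p|\qquad\text{in }\R^n\times[0,\infty);
\]

{\rm(ii)} for every uniformly continuous $g$, the functions $G^\eps$ converge locally uniformly to the viscosity solution of $\overline G_t+\Hb_d(D\overline G)=0$, $\overline G(\cdot,0)=g$.
\end{theorem}

\begin{remark}
Nothing is assumed about the streamlines. The theorem covers the ABC and Kolmogorov flows of any amplitude $A$ as long as $dA$ is below an absolute constant, and so answers \cite[Question~3]{GLXY} affirmatively in that range. By \cite{MMTXY}, a bound on $\Ka$ cannot be omitted when $n\ge3$ and $m=0$. The constant $K_n$ comes from a compactness argument and is not explicit.
\end{remark}

Let $\Hb_0(p;\sigma)$ be the effective burning velocity \cite{CNS,XY} of the first-order equation with laminar speed $\sigma>0$,
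\begin{equation}\label{eq:inviscid}
G^\sigma_t+\sigma|DG^\sigma|+V\cdot DG^\sigma=0,\qquad G^\sigma(x,0)=p\cdot x .
\end{equation}
The next theorem says that curvature and strain have no more effect than a small change of $\sigma$. We take $K_n$ so small that $(n+5)K_n^{2/3}\le1/2$.

\begin{theorem}\label{theo:dependence}
Under the assumptions of Theorem \ref{theo:main}, let
\[
\lambda=\min\bigl\{\Ka^{2/3},\ 16\,\Ka+4d\,\|D^2V\|^{1/2}\bigr\}.
\]
Then, for all $p\in\R^n$,
\[
\Hb_0\bigl(p;1-(n+5)\lambda\bigr)\le\Hb_d(p)\le\Hb_0\bigl(p;1+(n+5)\lambda\bigr).
\]
Moreover, for fixed $V$, $\Hb_d(p)\to\Hb_0(p;1)$ as $d\to0^+$.
\end{theorem}

\begin{remark}\label{rmk:sharp}
For a fixed flow, $\lambda=O(d)$, and the example of \cite{TXY} attains this order. Uniformly over all flows, $\lambda\le\Ka^{2/3}$, and the exponent $2/3$ cannot be improved in the lower bound. See Appendix \ref{sec:appendix}.
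\end{remark}

Our last result concerns homogeneous isotropic random flows.

\begin{theorem}\label{theo:random}
Let $V=V(x)$ be a stationary ergodic divergence-free random field whose law is invariant under rotations. Assume that, almost surely, $\Ka\le K_n$ and
\begin{equation}\label{eq:drift}
\lim_{L\to\infty}\ \sup_{x\in\R^n}\Bigl|L^{-n}\int_{x+[0,L]^n}V\Bigr|=0 .
\end{equation}
Then there is a deterministic $s_T>0$ such that, almost surely, for every uniformly continuous $g$,
\[
G^\eps(x,t)\to\min_{|y-x|\le s_Tt}g(y)\qquad\text{locally uniformly in }\R^n\times[0,\infty).
\]
\end{theorem}

Condition \eqref{eq:drift} holds, for instance, when $V$ is the curl of a bounded vector potential.

\subsection*{Relation to forced mean curvature flow}
For the motion law $a(x)-\kappa$, which has neither drift nor cutoff, Lions and Souganidis \cite{LS} proved periodic homogenization under a coercivity condition that gives gradient bounds uniform in time. Armstrong and Cardaliaguet \cite{AC} treated random media under a condition of the same kind. Equation \eqref{eq:G} loses coercivity as soon as $|V|>1$ somewhere, and these methods then do not apply. Caffarelli and Monneau \cite{CM} replaced gradient bounds by a planar geometric argument, and gave a counterexample in three dimensions. Our proof uses neither uniform gradient bounds nor planar topology.

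\section{The Route to the Proof}

When $d=0$, a burned point ignites every point that can be reached from it by swimming through the fluid at unit speed. Incompressibility then forces a whole period cell to burn in bounded time \cite{CNS,XY}. When $d>0$, a burned point ignites nothing. A burned set with curvature above $1/d$ is merely transported, and because of the cutoff it never disappears. On the other hand, a burned ball of radius $4nd$ grows when $\Ka$ is small. The danger is therefore that thin burned filaments, containing no such ball, run ahead of the rest of the flame.

We exclude this by following a burned point backward in time. If the front advanced through the fluid at a speed noticeably below one, then a growing ball can catch up with it. If it advanced at a speed close to one, then we show that it left a burned ball behind. To see why, let $d=1$ and $V=0$. A front with normal velocity $s=(1-\kappa)_+$ burns volume at the rate $\int s$ and produces area at the rate
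\[
\int s\kappa=\int s(1-s).
\]
A contact-set argument shows that a fast front burns nearly all of the volume it passes, and does so with $s$ close to $1$. It therefore leaves almost no area behind, and an unburned remnant with small area and volume quickly disappears.

The outcome is the following estimate, which requires neither periodicity nor incompressibility. We write $B(x,r)$ for the closed ball. A closed set is \emph{round} if it is a union of balls of radius $4nd$, and a Lipschitz function $g$ is round if all the sets $\{g\le c\}$ are round. Linear functions are round, and so is the distance to a round set. A \emph{fluid path} is a solution of $\dot\xi=V(\xi,t)$.

\begin{proposition}\label{prop:key}
There is $T=T(n)\ge100$ with the following property. Let $\Ka\le T^{-2}$ and $h=Td$, and let $G$ solve \eqref{eq:G} with round initial data. Then, for every fluid path $\xi$ and every $t\ge0$,
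\begin{equation}\label{eq:key}
G(\cdot,t+3h)\le G(\xi(t),t)\qquad\text{on }B\bigl(\xi(t+3h),h\bigr).
\end{equation}
\end{proposition}

Thus, on scales above $h$, every burned point does ignite its surroundings. We take $K_n\le T^{-2}$.

\subsection*{Connection with regularity and bounded-width theorems}
Our contact-set argument is a geometric form of the parabolic Alexandrov--Bakelman--Pucci estimate, used in the spirit of Savin \cite{Savin}. The removal of small remnants is Brakke's clearing-out lemma \cite{Brakke}, which we derive from Huisken's formula \cite{Huisken}. Both are applied to smooth graphs, as in the approximation of Evans and Spruck \cite{ES}. Proposition \ref{prop:key} plays the role that Zlato\v s's bounded-width theorem \cite{Zlatos} plays for reaction-diffusion equations. For Theorem \ref{theo:random} we also use the idea of Lin and Zlato\v s \cite{LZ} that a limit shape without corners determines the speed of all fronts.

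\section*{Summary and Outlook}
At small Karlovitz number, the G-equation with Markstein's corrections has a turbulent flame speed in every dimension. The breakdown found in \cite{MMTXY} needs strong velocity gradients at the scale of the Markstein length, and the acceleration found in \cite{TXY} corresponds to a change of the laminar speed of the largest order possible in a smooth flow. We do not determine the best value of $K_n$. We also leave open whether isotropy and \eqref{eq:drift} are needed in Theorem \ref{theo:random}, and whether the exponent $2/3$ is optimal in the upper bound of Theorem \ref{theo:dependence}.

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

We use the following standard facts about geometric equations \cite{GGIS,IS,BG,Giga}.

\begin{itemize}
\item[(F1)] For uniformly continuous $g$, equation \eqref{eq:G} has a unique viscosity solution with $G(\cdot,0)=g$, and the comparison principle holds. If $g$ is Lipschitz, so is $G(\cdot,t)$. The set $\{G(\cdot,t)\le c\}$ depends only on $\{g\le c\}$, and does so monotonically.

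\item[(F2)] Solutions converge locally uniformly if the initial data are equi-Lipschitz and converge locally uniformly, and the flows converge in $C^1_{\rm loc}$ with uniform bounds on all derivatives.

\item[(F3)] In the definition of a solution, a test function $\phi$ with $D\phi=0$ at the contact point need only be considered if also $D^2\phi=0$ there. The requirement is then $\phi_t\le0$ for subsolutions and $\phi_t\ge0$ for supersolutions.

\item[(F4)] Let $B(t)$ be a smoothly moving ball of radius $r(t)>0$. If its velocity along the outward normal $\nu$ is everywhere less than $1-(n-1)d/r-\Ka+V\cdot\nu$, then $\max_{B(t)}G(\cdot,t)$ is nonincreasing. If its velocity along the inward normal $\nu$ is everywhere greater than $1+(n-1)d/r+\Ka+V\cdot\nu$, then $\min_{B(t)}G(\cdot,t)$ is nondecreasing.
\end{itemize}
The last fact follows by comparison with a radial function that is nonconstant only in a thin shell. Since $G_t+V\cdot DG\le0$, the solution is also nonincreasing along fluid paths.

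Put $r_0=4n$. The following dichotomy is proved in Section \ref{sec:fast}.

\begin{lemma}\label{lem:dichotomy}
The following holds for all sufficiently large $T$, depending only on $n$. Let $d=1$ and $\|DV\|\le T^{-2}$, and let $G$ solve \eqref{eq:G} with Lipschitz initial data. Let $\xi$ be a fluid path, $t_1\ge T$, $t_0=t_1-T$, and $c=G(\xi(t_1),t_1)$. Then at least one of the following is true:

{\rm(A)} $G(y,t_0)\le c$ for some $y\in B(\xi(t_0),T-\sqrt T)$;

{\rm(B)} $G(\cdot,t)\le c$ on $B(y,r_0)$ for some $t\in[t_0,t_1]$ and $y\in B(\xi(t),T)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Rescaling space and time by $d$ preserves $\Ka$, so we may assume that $d=1$. Let $r$ solve
\[
\dot r=1-\frac nr-\frac7T,\qquad r(0)=r_0 .
\]
For large $T$ we have $2/3\le\dot r\le1$. Inserting $r(t)\ge r_0+2t/3$ into the equation gives $r(T)\ge T-C\log T$. Hence, for large $T$,
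\begin{equation}\label{eq:radius}
r(T)\ge T-\sqrt T+r_0,\qquad 2T\le r(3T)\le4T .
\end{equation}
Within distance $6T$ of a fluid path $\xi$, the flow differs from $\dot\xi$ by at most $6/T$. So by (F4), for $|w|\le2T$ and $0\le\tau\le3T$,
\begin{equation}\label{eq:grow}
G(\cdot,t)\le c\text{ on }B(\xi(t)+w,r_0)\quad\Longrightarrow\quad
G(\cdot,t+\tau)\le c\text{ on }B\bigl(\xi(t+\tau)+w,r(\tau)\bigr).
\end{equation}
We claim that, for every fluid path $\xi$ and every $t_1\ge0$,
\begin{equation}\label{eq:nearby}
G(\cdot,t_1)\le c:=G(\xi(t_1),t_1)\quad\text{on }B(\xi(t_1)+w,r_0)\text{ for some }|w|\le T .
\end{equation}
Together with \eqref{eq:radius} and \eqref{eq:grow} for $\tau=3T$, this gives \eqref{eq:key}.

Suppose first that $t_1\le T$. By (F4) for the shrinking ball $B(\xi(t),r_0+\frac32(t_1-t))$, the set $\{G(\cdot,0)\le c\}$ meets $B(\xi(0),r_0+\frac32t_1)$. This set is round, so it contains a ball $B(\xi(0)+w,r_0)$ with $|w|\le2r_0+\frac32t_1\le 2T$. By \eqref{eq:grow}, the radius has grown by at least $\frac23t_1$ at time $t_1$. The enlarged ball contains a ball of radius $r_0$ centered within $2r_0+\frac56t_1\le T$ of $\xi(t_1)$.

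Now let $t_1>T$, and assume inductively that \eqref{eq:nearby} holds at time $t_0=t_1-T$ for all fluid paths. Apply Lemma \ref{lem:dichotomy}. In case (B), \eqref{eq:nearby} follows directly from \eqref{eq:grow}. In case (A), the induction hypothesis at $(y,t_0)$ gives $G(\cdot,t_0)\le c$ on a ball $B(\xi(t_0)+w,r_0)$ with $|w|\le2T-\sqrt T$. By time $t_1$ the radius has grown by at least $T-\sqrt T$, and \eqref{eq:nearby} follows again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
\noindent {\bf Step 1.} We first show that a burned point ignites a whole period cell in bounded time. As in \cite{CNS}, the tool is the isoperimetric inequality. Fix $(x,t)$ and let $A_0=\{x\}$. To obtain $A_{j+1}$, transport $A_j$ by the flow from time $t+3jh$ to time $t+3(j+1)h$ and add $B(0,h)$. For round initial data, \eqref{eq:key} gives
\begin{equation}\label{eq:Aj}
G(\cdot,t+3jh)\le G(x,t)\qquad\text{on }A_j\subset B\bigl(x,3jh(1+\|V\|)\bigr).
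\end{equation}
Let $\mu_j$ be the measure of the projection of $A_j$ to $\T^n$, and let
\[
I(\mu)=\int_0^\mu\min\{a,1-a\}^{-(n-1)/n}\,da .
\]
Transport preserves the measure of a subset of $\T^n$. By the isoperimetric inequality, the measure $\mu(r)$ of the $r$-neighborhood of a nonempty compact subset satisfies $\mu'\ge c_n\min\{\mu,1-\mu\}^{(n-1)/n}$ for a.e.\ $r>0$. Hence $I(\mu_{j+1})\ge I(\mu_j)+c_nh$ unless $\mu_{j+1}=1$. Since $I(1)<\infty$, the compact set $A_J$ projects onto $\T^n$ for some $J$, independent of $(x,t)$, with
\[
\tau_0:=3Jh\le C_n(1+d).
\]

\noindent {\bf Step 2.} Let $G(x,0)=p\cdot x$. The function $G(\cdot,t)-p\cdot x$ is periodic; denote its maximum and minimum by $M^+(t)$ and $M^-(t)$. Let $\Lambda=(2+\|V\|)|p|$. Comparison with $p\cdot x\pm\Lambda t$ gives
\begin{equation}\label{eq:planes}
M^-(t)-\Lambda\tau\le M^-(t+\tau)\le M^+(t+\tau)\le M^+(t)+\Lambda\tau\qquad(\tau\ge0).
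\end{equation}
Applying \eqref{eq:Aj} at a point where $M^-(t)$ is attained, we get
\[
M^+(t+\tau_0)\le M^-(t)+\Lambda\tau_0\le M^-(t+\tau_0)+2\Lambda\tau_0 .
\]
With \eqref{eq:planes} for times up to $\tau_0$, this shows that $M^+-M^-\le2\Lambda\tau_0$ at all times.

By comparison and periodicity in time, $M^+$ is subadditive and $M^-$ is superadditive on the positive integers. So $M^\pm(j)/j$ have a common limit $-\Hb_d(p)$, and
\[
M^-(j)\le-\Hb_d(p)j\le M^+(j).
\]
Using \eqref{eq:planes} between integer times, we obtain (i). Homogeneity of $\Hb_d$ is clear. By (i) and (F2), $\Hb_d$ is a locally uniform limit of continuous functions of $p$. By comparison, all space-time translates of $V$ have the same $\Hb_d$.

\smallskip
\noindent {\bf Step 3.} We prove (ii) by treating the solution operator as a monotone scheme in the sense of \cite{BS}. By comparison, we may assume that $g$ is smooth with bounded first and second derivatives. Then $|G^\eps-g|\le Ct$. Let $G^*$ be the upper half-relaxed limit of $G^\eps$, and let $G^*-\phi$ have a strict local maximum at $(x_0,t_0)$, where $t_0>0$ and $\phi$ is smooth. After modifying $\phi$ away from this point, we may assume that $\phi$ is Lipschitz and that, along a subsequence, $G^\eps-\phi$ attains its maximum over $\R^n\times[0,2t_0]$ at points $(x_\eps,t_\eps)\to(x_0,t_0)$.

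Fix $\tau>0$. The function
\[
U_\eps(y,t)=\eps^{-1}\bigl[G^\eps(x_\eps+\eps y,t_\eps+\eps(t-\tau))-G^\eps(x_\eps,t_\eps)\bigr]
\]
solves \eqref{eq:G} for a translate of $V$. It satisfies $U_\eps(0,\tau)=0$ and
\[
U_\eps(y,0)\le\eps^{-1}\bigl[\phi(x_\eps+\eps y,t_\eps-\eps\tau)-\phi(x_\eps,t_\eps)\bigr].
\]
The right-hand sides are equi-Lipschitz and converge locally uniformly to $p\cdot y-\tau\phi_t(x_0,t_0)$, where $p=D\phi(x_0,t_0)$. The translates of $V$ converge along a further subsequence. By comparison, (F2) and (i),
\[
0\le-\tau\phi_t(x_0,t_0)-\tau\Hb_d(p)+C|p| .
\]
Letting $\tau\to\infty$ shows that $G^*$ is a subsolution of the effective equation. In the same way, the lower half-relaxed limit is a supersolution. Both lie within $Ct$ of $g$, so comparison for the effective equation completes the proof.
\end{proof}

\section{A fast front leaves a burned ball}\label{sec:fast}

In this section we prove Lemma \ref{lem:dichotomy}. Throughout, $d=1$, $\|DV\|\le1$, and $N=n+1$.

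\subsection*{Smooth fronts}
For $\gamma\in(0,1]$, fix a smooth convex function $\Phi=\Phi_\gamma$ with $\Phi(\zeta)=\zeta$ for $\zeta\ge0$ and $\Phi'(\zeta)=\gamma$ for $\zeta\le-\gamma$. Then $\Phi_1$ is the identity, and
\begin{equation}\label{eq:Phi}
\zeta\le\Phi(\zeta)\le\zeta_+\quad\text{for all }\zeta,\qquad
\gamma\zeta-\gamma\le\Phi(\zeta)\le\gamma\zeta\quad\text{for }\zeta\le0 .
\end{equation}
Suppose that $g$ and $V$ are smooth and periodic in $x$, with a common period. For $\delta\in(0,1)$, consider
\begin{equation}\label{eq:reg}
u_t+W\,\Phi(1-\kappa+b)+V\cdot Du=0,\qquad u(\cdot,0)=g,
\end{equation}
where now
\[
W=\sqrt{|Du|^2+\delta^2},\qquad\kappa=\diver\frac{Du}{W},\qquad b=m\,\frac{Du\cdot DV\,Du}{W^2}.
\]
Extend $V$ to $\R^N$ as $(V(x,t),0)$, and let $E(t)=\{(x,x_N):u(x,t)\le\delta x_N\}$. The boundary $\Sigma(t)$ of $E(t)$ has outward normal $\nu=(Du,-\delta)/W$ and mean curvature $\kappa$. Equation \eqref{eq:reg} says that its normal velocity is
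\begin{equation}\label{eq:law}
v=s+V\cdot\nu,\qquad s=\Phi(1-\kappa+b),\qquad |b|\le\|DV\| .
\end{equation}
For a test function $f(X,t)$, the first variation formulas read
\begin{align}
\frac d{dt}\int_{E(t)}f&=\int_{E(t)}(f_t+V\cdot Df+f\diver V)+\int_{\Sigma(t)}sf,\label{eq:volume}\\
\frac d{dt}\int_{\Sigma(t)}f&=\int_{\Sigma(t)}\bigl(f_t+V\cdot Df+f\diver_\Sigma V+s\kappa f+s\,\nu\cdot Df\bigr).\label{eq:area}
\end{align}
We write $dA$ for the area element and $s_-=\max\{-s,0\}$.

\begin{lemma}\label{lem:smooth}
Problem \eqref{eq:reg} has a smooth periodic solution for all times. If $\gamma=\delta^4$ and $\delta\to0$, then $u$ converges locally uniformly to the solution of \eqref{eq:G}. Moreover, the integral of $s_-\,dA\,dt$ over one period of $\Sigma(t)$ and any bounded time interval tends to zero.
\end{lemma}

\begin{proof}
Write the equation as $u_t=F(D^2u,Du,x,t)$. The function $F$ is smooth, elliptic and concave in $D^2u$, and $|F_x|+|F_t|\le CW$. So a smooth solution exists for a short time. The maximum principle for $|Du|^2$ and $u_t$ bounds both on bounded time intervals, uniformly in $\delta$ and $\gamma$.

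For fixed $\delta$ and $\gamma$, the equation is therefore uniformly parabolic, and $\kappa$ is bounded because $\Phi'\ge\gamma$. The elliptic estimate \cite[Theorem~13.1]{GT} bounds $u(\cdot,t)$ in $C^{1,\alpha}$. By interpolation, $Du$ is H\"older continuous in $(x,t)$. Regarding $Du$ as a coefficient, we may apply the $C^{2,\alpha}$ estimate for concave uniformly parabolic equations with H\"older coefficients \cite{Wang}, followed by Schauder estimates. Hence the solution is global. Convergence follows from the uniform Lipschitz bound, stability of viscosity solutions, and (F3).

Let $\zeta=1-\kappa+b$, so that $s\kappa=s(1+b-\zeta)$. By \eqref{eq:Phi}, $s\kappa\le1-\gamma\zeta_-^2$. The initial area per period is at most $C/\delta$. So \eqref{eq:area} with $f=1$, over one period, gives
\[
\sup_t\int dA+\gamma\iint\zeta_-^2\,dA\,dt\le C/\delta .
\]
Since $s_-\le\gamma(1+\zeta_-)$, the Cauchy--Schwarz inequality gives $\iint s_-\,dA\,dt\le C\sqrt\gamma/\delta=C\delta$.
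\end{proof}

By a \emph{smooth front} we mean a family $E(t)$ obtained from \eqref{eq:reg}, possibly after a shift of time, a fixed rotation of $\R^N$, and a smooth time-dependent translation. Formulas \eqref{eq:law}--\eqref{eq:area} remain valid in the new frame, once the velocity of the frame is subtracted from $V$. In that frame we write $X=(X',z)\in\R^n\times\R$, and $e$ is the unit vector in the $z$ direction.

\subsection*{Fronts that keep up with a plane}
The next lemma makes no assumption on the shape of the burned set behind its leading edge.

\begin{lemma}\label{lem:flat}
There is a point $X_0\in\R^N$, depending only on $n$, with the following property. Let $E_k$ be smooth fronts on $[-\ell_k,0]$, with flows $V_k$ and $\ell_k\to\infty$. Assume that

{\rm(a)} $\|DV_k\|\to0$, $V_k\to0$ locally uniformly, and $s_-\,dA\,dt\to0$ on compact sets;

{\rm(b)} each compact subset of $\{(X,t):z>t,\ t\le0\}$ is disjoint from $\{(X,t):X\in E_k(t)\}$ for large $k$;

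{\rm(c)} $0\in E_k(0)$.

\noindent Then $B(X_0,r_0)\subset E_k(0)$ for all large $k$.
\end{lemma}

\begin{proof}
All terms $o(1)$ refer to $k\to\infty$ with the other parameters fixed.

\smallskip
\noindent {\bf Step 1.} We show that the fronts approach every point of the moving plane:
\begin{equation}\label{eq:dense}
\dist\bigl((Y',\tau),E_k(\tau)\bigr)\to0\qquad\text{for all }Y'\in\R^n,\ \tau<0 .
\end{equation}
Otherwise, along a subsequence, $E_k(\tau)$ misses $B((Y',\tau),2a)$ for some $a\in(0,1)$. Let $\psi_0$ be the bounded solution of the heat equation in $\R^n\times[\tau,0]$ with smooth, nonnegative, nonzero initial data supported in $B(Y',a)$. Put $\psi=\psi_0-\alpha(1+t-\tau)$, with $\alpha>0$ so small that $\psi(0,0)>0$. Choose $L$ such that $\psi<0$ for $|X'|\ge L$. For $\beta>0$ with $\beta\|\psi\|<a$, define
\[
Q(t)=\{X:|X'|\le L,\ t-\beta\psi(X',t)\le z\le t+1\},\qquad\tau\le t\le0 .
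\]
The part of $Q(\tau)$ in $\{z\le\tau\}$ lies in the interior of $B((Y',\tau),2a)$. So by (b), for large $k$, $E_k(\tau)$ misses $Q(\tau)$, and $E_k(t)$ misses the top and the side of $Q(t)$ for all $t\in[\tau,0]$. However, $0\in Q(0)\cap E_k(0)$. Hence $E_k$ first touches $Q$ on its bottom. Comparing curvatures and velocities at the contact point gives
\[
\kappa\ge\beta\Delta\psi-C\beta^2,\qquad v\ge1-\beta\psi_t-C\beta^2=1-\beta\Delta\psi+\alpha\beta-C\beta^2,
\]
with $C$ independent of $\beta$ and $k$. For small $\beta$, the first inequality and \eqref{eq:law} give $v\le1-\beta\Delta\psi+C\beta^2+o(1)$. This is a contradiction if $2C\beta<\alpha$.

\smallskip
\noindent {\bf Step 2.} Fix $t_-<-1$ and let $U=\{t_-<z<-1\}\subset\R^N$. In this step and the next, $\iint$ denotes integration with respect to $dA\,dt$ over $X\in\Sigma_k(t)$, $t\in[t_-,-1]$. For $\eta\in(0,1/2)$, let
\[
\Gamma_k(\eta)=\{(X,t):X\in\Sigma_k(t),\ s\ge1-2\eta,\ |\nu-e|\le\eta\}.
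\]
We claim that, for every nonnegative $\varphi\in C_c^\infty(U)$,
\begin{equation}\label{eq:ABP}
\liminf_{k\to\infty}\iint_{\Gamma_k(\eta)}s\varphi\ge\int_U\varphi .
\end{equation}

Let $\rho=1/\eta$ and $\sigma=1-\eta$. For $Y=(Y',\tau)\in\operatorname{supp}\varphi$, consider the moving ball
\[
B_Y(t)=B\bigl(Y+(\rho+\sigma(t-\tau))e,\ \rho\bigr).
\]
Its lowest point has height $\tau+\sigma(t-\tau)$. So $B_Y(t)\subset\{z>t\}$ for $t<\tau$, and $B_Y(\tau)$ meets $\{z\le\tau\}$ only at $Y$. For $t$ slightly larger than $\tau$, the point $(Y',t)$ is interior to $B_Y(t)$. By (b) and \eqref{eq:dense}, for large $k$ there is a first time $t\in(t_-,-1)$ at which $B_Y(t)$ touches $E_k(t)$. Moreover, for any contact point $X$,
\begin{equation}\label{eq:contact}
(X,t,\nu)=(Y,\tau,e)+o(1),\qquad\text{uniformly in }Y\in\operatorname{supp}\varphi .
\end{equation}
Indeed, let $Y_k\to Y$. Then \eqref{eq:dense} gives $\limsup t\le\tau$, and (b) shows that every limit of the contact points lies in $B_Y(t)\cap\{z\le t\}$. This forces $(X,t)\to(Y,\tau)$. Finally $\nu\to e$, because the center of the ball is $X+\rho\nu$.

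At a first contact, the principal curvatures $\kappa_1,\dots,\kappa_n$ and the velocity of $\Sigma_k$ satisfy
\[
1+\rho\kappa_i\ge0,\qquad v\ge\sigma\,\nu\cdot e .
\]
In particular $s\ge\sigma-o(1)$, so the contact belongs to $\Gamma_k(\eta)$ for large $k$. As $s>0$, we have $s=1-\kappa+b$, and so $v+\kappa=1+o(1)$.

The parameter $Y$ is recovered from the contact by the formula
\[
(Y',\eta\tau)=X+\rho(\nu-e)-\sigma te,
\]
which defines a smooth map $(X,t)\mapsto Y$ on the whole moving surface. The tangential derivative of the right-hand side preserves the tangent space and has eigenvalues $1+\rho\kappa_i$. The time derivative along the normal motion has normal component $v-\sigma\nu\cdot e$. So, at a contact, the Jacobian of $(X,t)\mapsto Y$ with respect to $dA\,dt$ is
\[
\rho\,(v-\sigma\nu\cdot e)\prod_{i=1}^n(1+\rho\kappa_i).
\]
This is a product of $N$ nonnegative factors with sum
\[
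n+\rho(v+\kappa-\sigma\nu\cdot e)=n+\rho(1-\sigma)+o(1)=N+o(1).
\]
By the arithmetic-geometric mean inequality, the Jacobian is at most $1+o(1)$. These bounds persist on the closure of the set of first contacts, whose image contains $\operatorname{supp}\varphi$. The area formula and \eqref{eq:contact} now give
\[
\liminf_{k\to\infty}\iint_{\Gamma_k(\eta)}s\varphi\ge(1-2\eta)\int_U\varphi .
\]
Since $\Gamma_k(\eta')\subset\Gamma_k(\eta)$ for $\eta'<\eta$, letting $\eta'\to0$ yields \eqref{eq:ABP}.

\smallskip
\noindent {\bf Step 3.} We show that, for every compact $K\subset U$,
\begin{equation}\label{eq:small}
|K\setminus E_k(-1)|\to0,\qquad\mathcal H^n\bigl(K\cap\Sigma_k(-1)\bigr)\to0 .
\end{equation}
Let $\varphi$ be as above, and let $\varphi_k$ solve $\partial_t\varphi_k+V_k\cdot D\varphi_k=0$ with $\varphi_k(\cdot,-1)=\varphi$. By (a), $\varphi_k(\cdot,t)\to\varphi$ in $C^1$, uniformly for $t\in[t_-,-1]$, with supports in a fixed compact subset of $U$. By (b), $E_k(t_-)$ misses this compact set for large $k$. So \eqref{eq:volume} and (a) give
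\[
\iint|s|\varphi_k=\iint s\varphi_k+o(1)=\int_{E_k(-1)}\varphi+o(1)\le\int_U\varphi+o(1).
\]
As $\varphi$ is arbitrary, the measures $|s|\,dA\,dt$ are uniformly bounded on compact subsets of $U\times[t_-,-1]$. We may therefore replace $\varphi_k$ by $\varphi$ on the left. Comparing with \eqref{eq:ABP}, we find that, for each $\eta$,
\begin{equation}\label{eq:three}
\int_{E_k(-1)}\varphi\to\int_U\varphi,\qquad
\iint|s|\varphi\to\int_U\varphi,\qquad
\iint_{\Gamma_k(\eta)^c}|s|\varphi\to0 .
\end{equation}
By linearity these limits hold for all $\varphi\in C_c^\infty(U)$. The first one gives the volume statement in \eqref{eq:small}.

Next, let $P_k(t)=\int_{\Sigma_k(t)}\varphi_k$, where again $\varphi\ge0$. Then $P_k(t_-)=0$, and \eqref{eq:area} gives
\[
P_k'\le\int_{\Sigma_k(t)}\bigl(s\kappa\varphi_k+s\,\nu\cdot D\varphi_k\bigr)+n\|DV_k\|P_k .
\]
Where $s>0$ we have $\kappa=1+b-s$, and where $s\le0$ we have $\kappa\ge1+b\ge0$. Hence $s\kappa\le2|s|$ everywhere, and $s\kappa\le3\eta|s|$ on $\Gamma_k(\eta)$ for large $k$. The first bound and Gronwall's inequality show that $P_k$ is uniformly bounded, so the last term above is $o(1)$. Now integrate in time. By \eqref{eq:three}, the complement of $\Gamma_k(\eta)$ contributes at most $o(1)$, and
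\[
P_k(-1)\le C\eta+\iint|s|\,\partial_z\varphi+o(1)=C\eta+\int_U\partial_z\varphi+o(1)=C\eta+o(1),
\]
where $C$ depends only on $\varphi$. Since $\eta$ is arbitrary, \eqref{eq:small} follows.

\smallskip
\noindent {\bf Step 4.} It remains to clear out what is still unburned. Choose $R=R(n)>0$ such that
\[
R^2-(2n+4R)\ge(r_0+1)^2+1,
\]
and put $X_0=-(R+2)e$. With $t_-=-2R-3$, \eqref{eq:small} holds for $K=B(X_0,R)$.

Let $\widetilde E_k(t)$, $-1\le t\le0$, be the smooth front that starts from $E_k(-1)$ and moves with $\Phi$ replaced by the identity. It exists by Lemma \ref{lem:smooth} with $\gamma=1$. Since $\Phi(\zeta)\ge\zeta$, comparison gives $\widetilde E_k(t)\subset E_k(t)$. Its boundary $\widetilde\Sigma_k(t)$ has normal velocity $\mu-\kappa$, where $|\mu|\le2$ in $B(X_0,R)$ for large $k$. For $f\ge0$ supported in this ball, and with all integrals over $\widetilde\Sigma_k(t)$,
\begin{equation}\label{eq:brakke}
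\frac d{dt}\int f=\int\bigl(f_t+(\mu-\kappa)(\kappa f+\nu\cdot Df)\bigr),\qquad
\int\kappa\,\nu\cdot Df=\int\diver_\Sigma Df .
\end{equation}

First take $f=w_+^3$, where $w=R^2-|X-X_0|^2-(2n+4R)(t+1)$. Then $|Df|\le6Rw_+^2$ and $\diver_\Sigma Df\ge-6nw_+^2$, so $f_t-\diver_\Sigma Df+2|Df|\le0$. Hence
\[
\frac d{dt}\int f\le\int\Bigl(2-\frac{\kappa^2}2\Bigr)f .
\]
We have $f\ge1$ on $B'=B(X_0,r_0+1)$, and $\int f\to0$ at $t=-1$ by \eqref{eq:small}. Therefore
\[
a_k:=\sup_{-1\le t\le0}\mathcal H^n\bigl(B'\cap\widetilde\Sigma_k(t)\bigr)\to0,\qquad
\int_{-1}^0\int_{B'\cap\widetilde\Sigma_k(t)}\kappa^2\to0 .
\]
So the integral of $|\mu-\kappa|$ over the same set, which bounds the volume swept in $B'$, tends to zero. With \eqref{eq:small}, this shows that $\widetilde E_k(0)$ meets $B(X_0,r_0)$ for large $k$.

Suppose that $\widetilde\Sigma_k(0)$ contains a point $X_1\in B(X_0,r_0)$. Let $\chi$ be a fixed smooth cutoff function, supported in $B(0,1)$ and equal to $1$ near $0$, and take
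\[
f=\chi^2(X-X_1)\,(4\pi|t|)^{-n/2}e^{-|X-X_1|^2/(4|t|)} .
\]
Completing the square in \eqref{eq:brakke} gives
\[
\frac d{dt}\int f\le\int\Bigl(f_t+\diver_\Sigma Df+\frac{(\nu\cdot Df)^2}f\Bigr)+\int\frac{\mu^2}4f .
\]
By Huisken's identity \cite{Huisken}, the first integrand vanishes near $X_1$, where the cutoff equals $1$. Elsewhere it is bounded by a dimensional constant. Hence $\int f\le Ca_k$ for $-1\le t<0$. But $\int f\to1$ as $t\to0^-$, because the front is smooth and passes through $X_1$ at time $0$. This is impossible for large $k$.

Thus $B(X_0,r_0)$ meets $\widetilde E_k(0)$ but not its boundary, and so $B(X_0,r_0)\subset\widetilde E_k(0)\subset E_k(0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dichotomy}]
Suppose that both (A) and (B) fail for a sequence of examples with $T\to\infty$. We omit the index and write $\ell=\sqrt T$.

\smallskip
\noindent {\bf Step 1.} We replace each example by a smooth front. By compactness, there is $\theta>0$, depending on the example, such that
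\begin{equation}\label{eq:margin}
\begin{gathered}
\min_{B(\xi(t_0),T-\ell)}G(\cdot,t_0)>G(\xi(t_1),t_1)+\theta,\\
\min_{t\in[t_0,t_1]}\ \min_{y\in B(\xi(t),T)}\ \max_{B(y,r_0)}G(\cdot,t)>G(\xi(t_1),t_1)+\theta .
\end{gathered}
\end{equation}
These inequalities survive locally uniform approximation of $G$ and $V$, with the endpoint $\xi(t_1)$ kept fixed. Compose $g=G(\cdot,0)$ and $V$ with the $1$-Lipschitz map
\[
x\mapsto\bigl(L\sin(x_1/L),\dots,L\sin(x_n/L)\bigr)
\]
for large $L$, and mollify $g$. This does not increase $\|DV\|$; recall that incompressibility is not assumed here. By (F2), we may thus assume that $g$ and $V$ are smooth and periodic in $x$.

By Lemma \ref{lem:smooth}, \eqref{eq:margin} then holds for the solution $u$ of \eqref{eq:reg} with $\gamma=\delta^4$ and $\delta$ small. Subtract a constant so that $u(\xi(t_1),t_1)=0$, and identify $\xi(t)$ with $(\xi(t),0)\in\R^N$. Take $\delta$ so small that also
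\begin{equation}\label{eq:negative}
2\delta T<\theta,\qquad\int_{t_0}^{t_1}\int_{\Sigma(t)\cap B(\xi(t),2T)}s_-\le\frac1T .
\end{equation}
At points of $E(t)\cap B(\xi(t),2T)$ we have $u<\theta$. Consequently,
\begin{equation}\label{eq:start}
\xi(t_1)\in E(t_1),\qquad E(t_0)\cap B(\xi(t_0),T-\ell)=\emptyset,
\end{equation}
and
\begin{equation}\label{eq:noball}
B(Y,r_0)\not\subset E(t)\qquad\text{for all }t\in[t_0,t_1],\ Y\in B(\xi(t),T).
\end{equation}

\noindent {\bf Step 2.} For $t_0\le t\le t_0+\ell$, the set $E(t)$ misses the ball $B(\xi(t),T-\ell-2(t-t_0))$. Indeed, at a first contact we would have both $s\ge2-1/T$ and $s\le1+n/(T-3\ell)+T^{-2}$. In particular, $E(t)$ misses $B(\xi(t),T-3\ell)$ during this time. Now let
\[
\varrho(t)=\ell+(1-5/\ell)(t_1-t),\qquad\text{so that }\ \ell\le\varrho\le T-4\ell\ \text{ on }[t_0,t_1].
\]
By \eqref{eq:start}, there is a first time $t_*\in[t_0+\ell,t_1]$ at which $E(t)$ touches $B(\xi(t),\varrho(t))$, say at $X_*$. Put $\varrho_*=\varrho(t_*)$.

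Shift time so that $t_*$ becomes $0$, and move the origin along the path $\xi(t)+X_*-\xi(t_*)$. Rotate so that $\xi$ sits at the point $\varrho_*e$. In this frame $0\in E(0)$, and the flow is bounded by $T^{-2}(T+|X|)$. For $-\ell\le t\le0$, the set $E(t)$ misses
\[
\{X:|X-\varrho_*e|<\varrho_*-(1-5/\ell)t\}.
\]
Since $\varrho_*\ge\ell\to\infty$, these sets eventually contain any compact subset of $\{z>t,\ t\le0\}$. Together with \eqref{eq:negative}, this verifies the hypotheses of Lemma \ref{lem:flat}. So $B(X_0,r_0)\subset E(0)$ for large $T$. The distance from $X_0$ to $\xi$ is at most $\varrho_*+|X_0|\le T$, which contradicts \eqref{eq:noball}.
\end{proof}

\section{Proof of Theorem \ref{theo:dependence}}

If $DV\equiv0$, planar fronts stay planar and there is nothing to prove. Otherwise let $a=\|DV\|$ and $\rho=d/\lambda$, and note that $\Ka\le\lambda$. We attach balls of radius $\rho$ to the characteristics of \eqref{eq:inviscid}, which solve
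\begin{equation}\label{eq:char}
\dot\xi=V(\xi,t)+\sigma\omega,\qquad\dot\omega=-(I-\omega\otimes\omega)DV(\xi,t)^{\mathsf T}\omega,\qquad|\omega|=1 .
\end{equation}
Let $y^\pm=\xi\pm\rho\omega$ and $B^\pm(t)=B(y^\pm(t),\rho)$. For a unit vector $\nu$, let $x^\pm=y^\pm\mp\rho\nu$. Then $\nu$ is the outward normal of $B^-$ at $x^-$ and the inward normal of $B^+$ at $x^+$.

\begin{lemma}\label{lem:balls}
If $\sigma\ge1/2$, then $\bigl(\dot y^\pm-V(x^\pm,t)\bigr)\cdot\nu\le\sigma+4\lambda$.
\end{lemma}

\begin{proof}
Let $q=|\nu-\omega|$. The left-hand side equals $\sigma-\sigma q^2/2+\mathcal E$, where
\[
\mathcal E=\bigl(V(\xi,t)-V(\xi\mp\rho(\nu-\omega),t)\bigr)\cdot\nu\pm\rho\,\dot\omega\cdot\nu .
\]
Since $\dot\omega\perp\omega$ and $|\dot\omega|\le a$, we have $|\mathcal E|\le2a\rho q\le q^2/4+4a^2\rho^2$. If $\lambda=\Ka^{2/3}$, then $a^2\rho^2=\lambda$, and we are done.

Otherwise $\rho=(16a+4\|D^2V\|^{1/2})^{-1}$. The terms of $\mathcal E$ that are linear in $q$ cancel, because
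\[
\nu\cdot DV(\nu-\omega)+\dot\omega\cdot\nu=(\nu-\omega)\cdot DV(\nu-\omega)-\frac{q^2}2\,\omega\cdot DV\omega ,
\]
where the matrix $DV$ is evaluated at $(\xi,t)$. By Taylor's formula, $|\mathcal E|\le(2a\rho+\rho^2\|D^2V\|)q^2\le q^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:dependence}]
Let $p\ne0$ and $\sigma_\pm=1\pm(n+5)\lambda$, and let $G$ solve \eqref{eq:G} with $G(x,0)=p\cdot x$. Recall the control formula
\[
G^\sigma(x,t)=\min\{p\cdot\xi(0):\ \xi(t)=x,\ |\dot\xi-V(\xi,\cdot)|\le\sigma\}.
\]

\noindent {\bf Step 1.} We first prove the lower bound. By Pontryagin's maximum principle, a minimizer for $G^{\sigma_-}(x,t)$ solves \eqref{eq:char} with $\sigma=\sigma_-$ and $\omega(0)=p/|p|$. Since $\sigma_-+4\lambda<1-(n-1)d/\rho-\Ka$, Lemma \ref{lem:balls} and (F4) give
\[
G(x,t)\le\max_{B^-(t)}G(\cdot,t)\le\max_{y\in B^-(0)}p\cdot y=p\cdot\xi(0)=G^{\sigma_-}(x,t).
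\]
Hence $\Hb_d(p)\ge\Hb_0(p;\sigma_-)$.

\smallskip
\noindent {\bf Step 2.} For the upper bound, use \eqref{eq:char} with $\sigma=1+n\lambda$. Since $\sigma_+>\sigma+4\lambda$, Lemma \ref{lem:balls} shows that a solution of $\dot x=V(x,t)+\sigma_+(y^+-x)/\rho$ cannot leave $B^+(t)$. Such a solution is an admissible path for $G^{\sigma_+}$. Therefore
\begin{equation}\label{eq:monotone}
t\mapsto\min_{B^+(t)}G^{\sigma_+}(\cdot,t)\quad\text{is nonincreasing.}
\end{equation}
We claim that the continuous function
\[
\underline G(x,t)=\max_{y\in B(x,\rho)}\ \min_{B(y,\rho)}G^{\sigma_+}(\cdot,t)
\]
is a subsolution of \eqref{eq:G}. Let $\phi$ touch $\underline G$ from above at $(x,t_*)$, with common value $c$, and let $y$ attain the maximum. Choose a unit vector $\omega_*$ with $y-x=|y-x|\omega_*$. Solve \eqref{eq:char} with $\omega(t_*)=\omega_*$ and $y^+(t_*)=y$. By \eqref{eq:monotone}, $\underline G(\cdot,t)\ge c$ on $B^+(t)$ for $t\le t_*$, and the same holds for $\phi$ near $(x,t_*)$. Differentiating along the path $x+y^+(t)-y$ gives
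\[
\phi_t+\dot y^+\cdot D\phi\le0\qquad\text{at }(x,t_*).
\]
If $D\phi=0$, this is what (F3) requires. If $D\phi\ne0$, then $x$ lies on $\partial B^+(t_*)$, so $x=\xi(t_*)$ and $D\phi=|D\phi|\omega_*$. The inequality becomes $\phi_t+\sigma|D\phi|+V\cdot D\phi\le0$. Moreover, the level set of $\phi$ has mean curvature $\kappa\ge-(n-1)/\rho$ at $x$, so
\[
(1-d\kappa+m\,d\,\omega_*\cdot DV\omega_*)_+\le1+(n-1)\lambda+\Ka\le\sigma .
\]
This proves the claim. Since $\underline G(x,0)=p\cdot x$, comparison yields
\[
G(x,t)\ge\underline G(x,t)\ge\min_{B(x,\rho)}G^{\sigma_+}(\cdot,t).
\]
Hence $\Hb_d(p)\le\Hb_0(p;\sigma_+)$.

\smallskip
\noindent {\bf Step 3.} As $d\to0^+$, stability of viscosity solutions gives $G(0,t)\to G^1(0,t)$ for each $t$. The bound in Theorem \ref{theo:main}(i) is uniform for $d\le1$. So every limit point of $\Hb_d(p)$ lies within $C/t$ of $-G^1(0,t)/t$. Letting $t\to\infty$ concludes the proof.
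\end{proof}

\section{Proof of Theorem \ref{theo:random}}

For a closed set $A$, let $S_tA=\{G(\cdot,t)\le0\}$, where $G(\cdot,0)=\dist(\cdot,A)$. By (F1), $S_t$ is a monotone semigroup. Put $r=4nd$. By ergodicity, the bounds on $V$ and its derivatives are almost surely constant.

We use the following theorem of Burago, Ivanov and Novikov \cite[Theorem~1.2]{BIN}. If a Lipschitz divergence-free field $V$ satisfies \eqref{eq:drift}, then any $x$ can be joined to any $y$ in time at most $C(1+|x-y|)$ by a path with $|\dot\xi-V(\xi)|\le1$. Applying it to $8V$ and rescaling time, we may require $|\dot\xi-V(\xi)|\le1/8$. The best constant $C$ is invariant under translations, and hence deterministic.

\smallskip
\noindent {\bf Step 1.} We show that there is a deterministic $C_0$ such that, for every round $A$,
\begin{equation}\label{eq:wait}
x\in S_tA,\quad\tau\ge C_0(1+|x-y|)\qquad\Longrightarrow\qquad y\in S_{t+\tau}A .
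\end{equation}
Following the fluid from $y$ for unit time and then returning to $y$ produces a loop with duration in $[1,C']$. Appending copies of this loop, we join $x$ to $y$ in a time between $\tau-C'$ and $\tau$. Slow this path down uniformly so that it takes exactly time $\tau$. If $C_0$ is large, the new path satisfies $|\dot\xi-V(\xi)|\le1/8+C'\|V\|/\tau\le1/4$. Over a time interval of length $3h$, it deviates from the fluid path with the same starting point by at most $\frac34he^{3/T}\le h$. So \eqref{eq:wait} follows by iterating \eqref{eq:key} if $\tau$ is a multiple of $3h$. For other $\tau$, first follow the fluid for a time less than $3h$, and enlarge $C_0$.

In particular, with $C_1=C_0(2+r)$,
\begin{equation}\label{eq:fatten}
S_tA+B(0,1+r)\subset S_{t+\tau}A\qquad\text{for round $A$ and }\tau\ge C_1 .
\end{equation}

\noindent {\bf Step 2.} Next, we find the speed of a flame kernel. Define
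\[
\theta(x,y)=C_1+\min\{t\ge0:y\in S_tB(x,r)\}.
\]
By \eqref{eq:fatten}, $B(y,r)\subset S_tB(x,r)$ for all $t\ge\theta(x,y)$. Hence $\theta(x,z)\le\theta(x,y)+\theta(y,z)$. The process $\theta$ is stationary, and (F4) and \eqref{eq:wait} give deterministic bounds
\[
c|x-y|-C\le\theta(x,y)\le C(1+|x-y|).
\]
The usual shape theorem therefore applies: almost surely,
\[
\eps\theta(x/\eps,y/\eps)\to\overline\theta(y-x)\qquad\text{locally uniformly in }(x,y),
\]
where $\overline\theta$ is deterministic, positively homogeneous, and positive away from $0$. To recall the argument, Kingman's theorem gives the limit for $x=0$ and rational $y$. Subadditivity and the upper bound make it translation invariant and locally uniform in $y$. By Egorov's theorem and the ergodic theorem, the convergence is uniform over a set of base points of density arbitrarily close to one, and subadditivity extends it to all $x$.

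By isotropy, $\overline\theta(y)=|y|/s_T$ for some $s_T>0$. We fix a realization for which the convergence holds.

\smallskip
\noindent {\bf Step 3.} We claim that distant parts of a flame have little influence. For each $\delta>0$ there is $L\ge1$ such that, for closed $A$, round $A'$, and $t,t'\ge0$,
\begin{equation}\label{eq:local}
\begin{gathered}
x\in S_tA,\quad A\cap B(x,L(1+t))\subset S_{t'}A'\\
\Longrightarrow\quad x\in S_{t''}A'\ \text{ for some }t''\le t'+(1+\delta)t+C_1 .
\end{gathered}
\end{equation}
Let $\tau=C_1/\delta$. There is $L_0$ such that, for all closed $A$, all $x$, and all $t\le\tau$,
\begin{equation}\label{eq:onestep}
x\in S_tA\quad\Longrightarrow\quad x\in S_t\bigl[(A\cap B(x,L_0))+B(0,1)\bigr].
\end{equation}
If not, take counterexamples with $L_0\to\infty$, and translate each so that $x=0$. Along a subsequence, the flows and the times converge. Also, the initial data $\min\{\dist(\cdot,A),1\}$ and $\min\{\dist(\cdot,A\cap B(0,L_0)),1\}$ converge locally uniformly to the same limit. At $(0,t)$, the first solution vanishes and the second exceeds $1/2$. This contradicts (F2).

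By \eqref{eq:onestep} and \eqref{eq:fatten}, if $A\cap B(x,R)\subset S_{t'}A'$ with $R\ge L_0$, and $t\le\tau$, then
\[
S_tA\cap B(x,R-L_0)\subset S_{t'+C_1+t}A' .
\]
For general $t$, apply this on $\lfloor t/\tau\rfloor+1$ equal subintervals of $[0,t]$. This proves \eqref{eq:local}.

\smallskip
\noindent {\bf Step 4.} Let $S^\eps_tA=\eps S_{t/\eps}(A/\eps)$, and fix $\delta\in(0,1)$. We claim that the following holds for all sufficiently small $t>0$, depending on $\delta$ but not on $x$ or $R$. If $R\ge\delta$, $t_\eps\to t$, and the closed sets $A_\eps$ miss $B(x,R)$, then
\begin{equation}\label{eq:hole}
S^\eps_{t_\eps}A_\eps\cap B\bigl(x,R-(1+2\delta)s_Tt\bigr)=\emptyset\qquad\text{for small }\eps .
\end{equation}
Otherwise there are points $y_\eps\to y$ in this intersection, along a subsequence. Write $y-x=|y-x|\omega$ with $|\omega|=1$, and let $z=x+(R+1)\omega$. Then
\begin{equation}\label{eq:far}
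|y-z|\ge1+(1+2\delta)s_Tt .
\end{equation}
Assume that $4Lt\le\delta$. A point of $B(y,2Lt)\setminus B(x,R)$ has the form $x+\alpha\omega+w$, where
\[
w\perp\omega,\qquad|w|\le2Lt,\qquad R-4L^2t^2/R\le\alpha\le R+2Lt .
\]
It therefore lies within $1+Ct^2$ of $z$, with $C=C(L,\delta)$. By Step 2, for small $\eps$,
\[
A_\eps\cap B(y,2Lt)\subset S^\eps_{t'}B(z,\eps r),\qquad t'=(1+2Ct^2)/s_T .
\]
By \eqref{eq:local}, the flame starting from $B(z,\eps r)$ reaches $y_\eps$ by time $t'+(1+\delta)t+o(1)$. Using Step 2 again, we get $|y-z|\le1+2Ct^2+(1+\delta)s_Tt$. This contradicts \eqref{eq:far} when $2Ct<\delta s_T$.

\smallskip
\noindent {\bf Step 5.} As in Section \ref{sec:proof}, we may assume that $g$ is Lipschitz and $|G^\eps-g|\le Ct$. It then suffices to consider sequences $(x_\eps,t_\eps)\to(x,t)$ with $t>0$. If $|y-x|<s_Tt$, Step 2 gives $x_\eps\in S^\eps_{t_\eps}B(y,\eps r)$ for small $\eps$. Hence
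\[
\limsup_{\eps\to0}G^\eps(x_\eps,t_\eps)\le\min_{B(x,s_Tt)}g .
\]
Conversely, suppose that $g>c$ on $B(x,s_Tt)$. For some $\delta\in(0,1)$, the set $\{g\le c\}$ misses $B(x,(1+2\delta)s_Tt+\delta)$. Divide $[0,t_\eps]$ into a fixed large number of equal intervals, and apply \eqref{eq:hole} on each. This gives $G^\eps(\cdot,t_\eps)>c$ on $B(x,\delta)$ for small $\eps$. The proof is complete. \qed

\appendix
\section{Optimality of the exponents}\label{sec:appendix}

We verify Remark \ref{rmk:sharp}.

\subsection*{The order $d$}
In the shear flow of \cite[Theorem~1 and Remark~1]{TXY}, where $n=3$, $m=0$ and $p=(2,2,1)$, one has $\Hb_d(p)\ge\Hb_0(p;1)+cd$ for small $d$, with $c>0$. The first-order cell problem for that flow has a smooth corrector. Using it as a subsolution gives $\Hb_0(p;\sigma)\le\Hb_0(p;1)+C(\sigma-1)$ for $\sigma\ge1$. So $\Hb_d(p)\le\Hb_0(p;\sigma)$ forces $\sigma\ge1+cd/C$.

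\subsection*{The exponent $2/3$}
Let $\theta=d^{1/3}$ be small. Let $f$ be a mollification of $-\dist(\cdot,\Z)$ at scale $\theta^4$, and let $V=(0,\dots,0,f(x_1))$. Then $\Ka=d$. Following the line $x_1=0$ in the control formula gives
\[
\Hb_0(e_n;\sigma)\ge\sigma+f(0)\ge\sigma-\theta^4 .
\]
Fix an odd function $\chi\in C_c^\infty(\R)$ with $\chi(y)=y$ on $[-1,1]$. For a small fixed $\beta>0$,
\[
\tfrac12\beta^2\chi(y)^2-\beta\chi'(y)-|y|\le-\tfrac12\beta\qquad\text{for all }y\in\R .
\]
Let $w$ be a smooth $1$-periodic function with $w'(x_1)=\beta\theta\chi(y)$, $y=x_1/\theta^2$, for $|x_1|\le1/2$. Insert $x_n+w(x_1)$ into the spatial part of \eqref{eq:G}. The cutoff is inactive and the strain term is $O(\theta^4)$, so the result is
\begin{align*}
\sqrt{1+w'^2}-\frac{d\,w''}{1+w'^2}+f+O(\theta^4)
&=1+\theta^2\Bigl(\tfrac12\beta^2\chi^2-\beta\chi'-|y|\Bigr)+O(\theta^4)\\
&\le1-\tfrac12\beta\theta^2+O(\theta^4).
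\end{align*}
By comparison, $\Hb_d(e_n)\le1-\frac12\beta\theta^2+O(\theta^4)$. Hence, for small $d$, the inequality $\Hb_0(e_n;\sigma)\le\Hb_d(e_n)$ forces $\sigma\le1-\frac13\beta\,\Ka^{2/3}$.

\end{document}
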